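\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qtn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Gam}{\Gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\bs}{\backslash}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Alb}{Alb}

\title{Which products of curves are ball quotients?}
\author{Claude}
\date{Autonomous unpublished manuscript}

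\begin{document}

\maketitle

\begin{abstract}
This paper shows that a product $C_1 \times C_2$ of smooth projective curves is birational to a compact ball quotient if and only if $C_1$ and $C_2$ are defined over $\Qbar$. Earlier work of Stover gave special examples for each pair of genera. All such products arise from finite index subgroups of one Deligne--Mostow lattice, which can be chosen to be arithmetic or nonarithmetic. The main ingredient is that every curve over $\Qbar$ has a Belyi map whose ramification indices all divide six, which sharpens a recent theorem of Buonerba. As an application, a question of Gromov on domination by ball quotients is answered positively, with regular maps, for every smooth projective surface that is not of general type.
\end{abstract}

\section{Introduction}\label{sec:Intro}

A \emph{compact ball quotient} is a normal projective variety $\Gam \bs \bbB^n$, where $\Gam < \PU(n,1)$ is a cocompact lattice that may have torsion. Every smooth projective curve has this form. For $n \ge 2$, rigidity leaves only countably many, and it is hard to say which varieties they are or which varieties they dominate. The following is the smooth projective case of a question of Gromov \cite[p.~187]{Gromov}; see \cite[Question 1.1]{Stover}.

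\begin{qtn}[Gromov]\label{qtn:Gromov}
Given a smooth projective variety $V$, is some deformation of $V$ the target of a dominant map, regular or at least rational, from a ball quotient?
\end{qtn}

The main theorem of \cite{Stover} states that for all $g_1, g_2 \ge 0$, \emph{some} product of curves of genera $g_1$ and $g_2$ is birational to a compact ball quotient. It builds on examples of Deligne--Mostow \cite{DM} and Hirzebruch \cite{Hirzebruch}, and the curves are very special. For example, those of genus at least two are \'etale covers of $y^2 = x^5 + 1$. (When $g_1 = 1$ and $g_2 \ge 2$, the argument in \cite[Prop.~7.6]{Stover} gives a dominant map rather than a birational one.) This paper determines exactly which products occur.

\begin{thm}\label{thm:Main}
Let $\Lam < \PU(2,1)$ be either the arithmetic Deligne--Mostow lattice with weights $(8,5,5,3,3)/12$ or the nonarithmetic one with weights $(8,7,3,3,3)/12$. Both are cocompact. For smooth projective complex curves $C_1$ and $C_2$, the following are equivalent:
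\begin{enumerate}
\item $C_1$ and $C_2$ can be defined over $\Qbar$.
\item There is a finite index subgroup $\Gam < \Lam$ and a birational morphism $\Gam \bs \bbB^2 \to C_1 \times C_2$.
\item $C_1 \times C_2$ is birational to a compact ball quotient.
\item $C_1 \times C_2$ is rationally dominated by a compact ball quotient of some dimension.
\end{enumerate}
\end{thm}

The two orbifolds $\Lam \bs \bbB^2$ are blowups of $\bbP^1 \times \bbP^1$, and the subgroup $\Gam$ comes from a product of Belyi maps. In Belyi's theorem \cite{Belyi} the ramification indices are uncontrolled, whereas here they must divide the orbifold weights. Most of the paper is spent proving that this can be arranged.

\begin{thm}\label{thm:Belyi}
Let $C$ be a smooth projective curve over $\Qbar$ and $A \subset C(\Qbar)$ a finite set. There is a map $\beta : C \to \bbP^1$ over $\Qbar$, unbranched outside $\{0,1,\infty\}$, whose ramification indices divide $3$ over $0$ and $1$ and divide $6$ over $\infty$, and which has a simple pole at each point of $A$.
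\end{thm}

Bogomolov and Tschinkel \cite{BT02} asked whether the indices in Belyi's theorem can be bounded, and Buonerba recently showed that they can. He constructs one Belyi map with indices in $\{1,2,3,4,6\}$ \cite[Thm.~A]{Buonerba}, and another with index $3$ over $0$ and $1$ and indices in $\{1,2,3,4,12\}$ over $\infty$ \cite[Thm.~B]{Buonerba}. He also controls the field of definition, which is not attempted here. Together with the examples in \cite{Stover}, his work already gives the implication $(1) \Rightarrow (4)$. It does not supply the maps needed for $(2)$, because index four is incompatible with a curve of weight six on each of the two orbifolds. Theorem \ref{thm:Belyi} eliminates that index.

The proof owes a great deal to \cite{Buonerba}. The reduction to rational branch values, the use of Latt\`es maps and of a cyclic sextic cover, and the ideas of a $p$-adic nontorsion argument and of a $2$-adic normalization are all taken from there. Index four enters Buonerba's argument through a quartic cover that removes branch values one at a time, and through quadratic ramification over existing branch values of order two. Here the branch values are first converted to order three. The sextic cover is then made to do the work of the quartic one, using a family of elliptic curves with a rational point of order two, and the $2$-adic normalization is redone without creating index four. All the ingredients of Theorem \ref{thm:Belyi} are proved below.

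Turning to Question \ref{qtn:Gromov}, Stover answered its rational form for surfaces of Kodaira dimension $\kappa \le 0$ \cite[Thm.~1.4]{Stover} and singled out $\kappa = 1$ as the next case. The following settles that case and gives regular maps throughout. Deformation means the equivalence relation generated by smooth proper holomorphic families over connected bases.

\begin{thm}\label{thm:Kodaira}
Let $V$ be a smooth projective surface with $\kappa(V) \le 1$, and let $\Lam$ be either lattice in Theorem \ref{thm:Main}. There is a projective deformation $V'$ of $V$, a torsion-free finite index subgroup $\Gam < \Lam$, and a surjective holomorphic map $\Gam \bs \bbB^2 \to V'$. The same holds if $V$ is a smooth surface in $\bbP^3$ or has a finite \'etale cover that is a product of curves.
\end{thm}

For three factors, combining Buonerba's work with a fibration found by Deraux \cite{Deraux} gives the equivalence of $(1)$ and $(4)$.

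\begin{thm}\label{thm:Three}
A product of three smooth projective curves is rationally dominated by a compact ball quotient if and only if the curves can be defined over $\Qbar$. In that case it is the image of a holomorphic map from a smooth compact arithmetic quotient of $\bbB^3$.
\end{thm}

This paper does not answer Question \ref{qtn:Gromov} for arbitrary surfaces of general type or for products of four or more curves.

The passage from Belyi maps to ball quotients is in \S\ref{sec:DM}. Theorem \ref{thm:Belyi} is proved in \S\S\ref{sec:Marks}--\ref{sec:Four}, and Theorems \ref{thm:Main}, \ref{thm:Kodaira}, and \ref{thm:Three} in \S\ref{sec:Products}, \S\ref{sec:Kodaira}, and \S\ref{sec:Three}, respectively.

\section{Two Deligne--Mostow orbifolds}\label{sec:DM}

Let $\mu_1, \dots, \mu_{n+3} \in (0,1)$ be rational numbers with sum $2$ and no partial sum equal to $1$. Let $Q_\mu$ be the space of $(n+3)$-tuples of points of $\bbP^1$, modulo $\PGL_2(\bbC)$, in which any set of coincident points has total weight less than $1$. Write $Q^\circ$ for the locus of distinct points. Its complement is the union of the divisors $D_{ij}$, for $\mu_i + \mu_j < 1$, on which the points labeled $i$ and $j$ coincide.

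\begin{thm}[Deligne--Mostow {\cite[\S\S10--11]{DM}}]\label{thm:DM}
Suppose that $r_{ij} = (1 - \mu_i - \mu_j)^{-1}$ is an integer whenever $\mu_i + \mu_j < 1$. Then $Q_\mu = \Lam_\mu \bs \bbB^n$ for a cocompact lattice $\Lam_\mu < \PU(n,1)$. The map $\bbB^n \to Q_\mu$ is unbranched over $Q^\circ$ and has ramification index $r_{ij}$ over $D_{ij}$.
\end{thm}

Take $n = 2$ and write the five points as $(\infty, 0, 1, x, y)$. For the weights in Theorem \ref{thm:Main}, $Q_\mu$ is a blowup of $\bbP^1 \times \bbP^1$. For $a \in \{0,1,\infty\}$, the point $(a,a)$ is blown up exactly when the other two points of $\{0,1,\infty\}$ have total weight less than $1$, and the exceptional curve $E_a$ is the divisor on which those two points coincide; see \cite[Thm.~4.1]{KLW}. The weights $r_{ij}$ are as follows, where the column $L_a$ refers to both lines $x = a$ and $y = a$.
\[
\begin{array}{c|cccccc|c}
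\mu & L_0 & L_1 & L_\infty & x = y & E_0 & E_\infty & (m_0, m_1, m_\infty) \\ \hline
(8,5,5,3,3)/12 & 3 & 3 & 12 & 2 & - & 6 & (3,3,6) \\
(8,7,3,3,3)/12 & 6 & 2 & 12 & 2 & 12 & 6 & (6,2,6)
\end{array}
\]
The first lattice is arithmetic and the second is not \cite[p.~86]{DM}. In the last column, $m_a$ divides the weight of $L_a$, and also that of $E_a$ when this curve is present. Say that $\beta : C \to \bbP^1$ has \emph{type} $(m_0, m_1, m_\infty)$ if it is unbranched outside $\{0,1,\infty\}$ and its indices over each $a$ divide $m_a$.

The next proposition generalizes the way in which the genus two example of \cite[\S4]{Stover} covers a Deligne--Mostow orbifold. Compare also Braungardt's use of Belyi maps to construct covers of moduli surfaces \cite{Braungardt}.

\begin{prop}\label{prop:Cover}
Fix a row of the table, and let $\beta_j : C_j \to \bbP^1$, $j = 1,2$, have the type in that row. Suppose that $\beta_1 \times \beta_2$ factors into finite surjective maps $C_1 \times C_2 \to S \to \bbP^1 \times \bbP^1$ with $S$ normal. Then there is a finite index subgroup $\Gam < \Lam_\mu$ and a birational morphism $\Gam \bs \bbB^2 \to S$. If $\sigma \in S$ lies over $(\infty, \infty)$ and $S \to \bbP^1 \times \bbP^1$ is \'etale at $\sigma$, then near $\sigma$ this morphism is the blowup of $\sigma$.
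\end{prop}

\begin{proof}
Over $Q^\circ \subset \bbP^1 \times \bbP^1$, the product $\beta_1 \times \beta_2$ is an unbranched cover. Let $\gamma_{j,a}$ be the local monodromy of $\beta_j$ at $a$. Up to conjugacy, meridians of $x = a$, of $y = a$, and of $E_a$ act on a fiber by $(\gamma_{1,a}, 1)$, $(1, \gamma_{2,a})$, and $(\gamma_{1,a}, \gamma_{2,a})$. A meridian of the diagonal acts trivially. Hence the $r_{ij}$-th power of a meridian of any $D_{ij}$ acts trivially. The same is then true for the intermediate connected cover $S^\circ \to Q^\circ$.

Let $\bbB^\circ \subset \bbB^2$ be the preimage of $Q^\circ$. As $\bbB^2$ is simply connected, $\pi_1(\bbB^\circ)$ is normally generated by meridians of the deleted curves, and these map to conjugates of the powers just considered. Thus $S^\circ = \Gam \bs \bbB^\circ$ for a finite index subgroup $\Gam$ of the deck group $\Lam_\mu$. Since $\Gam \bs \bbB^2$ is normal and finite over $Q_\mu$, it is the normalization of $Q_\mu$ in the function field of $S$. Equivalently, it is the normalization of the main component of $S \times_{\bbP^1 \times \bbP^1} Q_\mu$. Projection to $S$ is the required morphism. The last assertion holds because $(\infty,\infty)$ is blown up in $Q_\mu$ and blowing up commutes with \'etale base change.
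\end{proof}

\section{Markings of the line}\label{sec:Marks}

A \emph{marking} is a function $w : \bbP^1(\Qbar) \to \{1,2,3,6\}$ equal to $1$ outside a finite set of \emph{marks}. The value $w(z)$ is the \emph{weight} of $z$. Write $w \to w'$ if there is a nonconstant $f \in \Qbar(z)$ with
\[
w(z)\, e_z(f) \ \big|\ w'(f(z)) \qquad \text{for all } z,
\]
where $e_z(f)$ is the ramification index. This relation is transitive. It allows one to change coordinates, add marks, and replace a weight by a multiple of it dividing $6$. Let $w_0$ be the marking with weights $3,3,6$ at $0,1,\infty$.

\begin{thm}\label{thm:Marks}
Every marking $w$ satisfies $w \to w_0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:Belyi}, assuming Theorem \ref{thm:Marks}]
A general pencil of large degree gives a map $F : C \to \bbP^1$ over $\Qbar$ that has all indices at most two and is unramified on $A$. Give weight $6$ to the branch values of $F$ and to the points of $F(A)$, and let $f$ realize $w \to w_0$. Then $f$ has type $(3,3,6)$ and has a simple pole at each mark. Take $\beta = f \circ F$.
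\end{proof}

The rest of this section describes the three kinds of maps used to prove Theorem \ref{thm:Marks}. Let $\zeta$ be a primitive cube root of unity, and put $k = \bbQ(\zeta)$, $\calO = \bbZ[\zeta]$, and $\delta = 1 + 2\zeta$, so that $\delta^2 = -3$.

\subsection*{Collapses}

Given three distinct points of $\bbP^1(k)$, let $u \in \PGL_2(k)$ send them to the cube roots of unity, and call $1 - u^3$ their \emph{collapse}. It sends all three points to $0$ without ramification. It has exactly two critical points, which have index three, lie in $\bbP^1(k)$, and map to $1$ and $\infty$. For the triple $\{a, b, \infty\}$, the critical points are the $z$ with
\begin{equation}\label{eq:Critical}
(z - a)/(b - a) \in \{-\zeta, -\zeta^2\}.
\end{equation}
Call a collapse \emph{safe} for $w$ if neither critical point is a mark. A safe collapse realizes $w \to w'$, where $w'$ has weights $6,3,3$ at $0,1,\infty$, and any other point has the least common multiple of the weights of its preimages.

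\subsection*{Latt\`es maps}

Let $\pi : \calE \to \bbP^1$ be the quotient of an elliptic curve by $-1$, with branch set $\Delta = \pi(\calE[2])$. For $N \ge 1$ and $T \in \calE[2]$, the \'etale map $R \mapsto [N]R + T$ descends to a map $L_{N,T}$ of $\bbP^1$. Comparing indices shows that $L_{N,T}$ has index two on $L_{N,T}^{-1}(\Delta) \ssm \Delta$ and is unramified elsewhere. If $N$ is even, it sends all of $\Delta$ to $\pi(T)$.

The following family is from \cite[\S2.1]{Buonerba}. For $t \in k$ with $t^3 \ne 1$, set
\[
c = 4(t^3 - 1), \qquad D(z) = z^3 + (3tz + c)^2, \qquad \calE_t : y^2 = D(z).
\]

\begin{lem}\label{lem:Hesse}
The curve $\calE_t$ is elliptic. In the coordinate $x = t + c/z$, its origin lies over $t$, its points of order two lie over the roots of $x^3 + 3tx^2 - 4$, and the points over $1, \zeta, \zeta^2$ have order three.
\end{lem}

\begin{proof}
Substitution gives $D(z) = c^2 (x - t)^{-3}(x^3 + 3tx^2 - 4)$. The last factor has discriminant $108c \neq 0$ and takes the value $c$ at $x = t$. This proves all but the final assertion. With $p_1 = c/(1-t) = -4(t^2 + t + 1)$, expanding gives
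\begin{equation}\label{eq:Flex}
D(z) = (z - p_1)^3 + \ell_1(z)^2, \qquad \ell_1(z) = \delta\big((t+2)z - (t+1)p_1\big).
\end{equation}
So $y = \ell_1(z)$ is a flex tangent at a point with $z = p_1$, that is, with $x = 1$. The substitution $(t,z) \mapsto (\zeta t, \zeta^2 z)$ preserves $D$ and multiplies $x$ by $\zeta$, which gives the other two values.
\end{proof}

\subsection*{Sextic maps}

This construction is from \cite[\S2.2]{Buonerba}, where case (3) of Lemma \ref{lem:Sextic} is proved. Consider the smooth projective curves
\[
W : s^6 = D(z), \qquad E : Y^2 = X^3 + 1,
\]
with the differentials $\eta = -dz/(2s^5)$ and $\omega = dX/(2Y)$. The ring $\calO$ acts on $E$ by $[\zeta](X,Y) = (\zeta X, Y)$, and $[a]^*\omega = a\omega$. The quotient of $E$ by $\calO^\times$ is $\rho = -X^3 = 1 - Y^2$. Its index over $y \in \bbP^1$ is $e(y)$, where $e(0) = 3$, $e(1) = 2$, $e(\infty) = 6$, and $e(y) = 1$ otherwise.

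An identity $D = (z - p)^3 + \ell^2$ with $\deg \ell \le 1$ gives a map
\[
P = \left(\frac{p - z}{s^2}, \frac{\ell}{s^3}\right) : W \to E, \qquad P^*\omega = \left(\ell - \tfrac{2}{3}(z - p)\ell'\right)\eta.
\]
Let $P_0$ and $P_1$ come from the definition of $D$ and from \eqref{eq:Flex}. Then $P_0^*\omega = (tz + c)\eta$ and $P_1^*\omega = \frac{\delta}{3}((t+2)z + c)\eta$, so $P_2 = [-\delta]P_1 - P_0$ has $P_2^*\omega = 2z\eta$. For a nonzero pair $(a,b) \in \calO^2$, define
\[
H = [a]P_0 + [b]P_2, \qquad H^*\omega = \big((at + 2b)z + ac\big)\eta.
\]
The automorphism $s \mapsto -\zeta s$ of $W$ multiplies each $P_j$, and hence $H$, by $[-\zeta]$. Therefore $\rho \circ H = G \circ z$ for a nonconstant $G \in k(z)$.

\begin{lem}\label{lem:Sextic}
The map $G$ has the following properties.
\begin{enumerate}
\item It has a simple pole at each root of $D$.
\item Suppose that $(at + 2b)z + ac$ has a root $z_0$ and $D(z_0) \neq 0$. Then $G(\infty) \in \{1, \infty\}$, with index $1$ or $3$. At a finite point $z$ with $D(z) \ne 0$, the index is $e(G(z))$ if $z \neq z_0$, and $2e(G(z))$ if $z = z_0$.
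\item Suppose that $at + 2b = 0$ and $a \notin 2\calO$. Then $G(\infty) = 1$, with index $3$. At a finite point $z$ with $D(z) \ne 0$, the index is $e(G(z))$.
\end{enumerate}
Here (1) is asserted under the hypothesis of either (2) or (3).
\end{lem}

\begin{proof}
For $R \in W$ over $z$, the index of $G$ at $z$ is $e_R(H)\, e(G(z))/e_R(z)$. The function $z$ on $W$ has index six over the roots of $D$, index two at each of three points over $\infty$, and no other ramification. The form $\eta$ has a double zero at each point over $\infty$ and no other zeros or poles. So in case (2), $H$ has index two over $z_0$ and is otherwise unramified. In case (3), it has index three over $\infty$ and is otherwise unramified.

A point over a root of $D$ is fixed by $s \mapsto -\zeta s$, so $P_0$, $P_1$, and $H$ send it to the only fixed point $O$ of $[-\zeta]$. This gives (1). At a point $R$ over $\infty$, the formulas for $P_0$ and $P_1$ show that $P_0(R) = P_1(R)$ is a point with $Y = 0$, hence of order two. Since $\delta \equiv 1 \pmod 2$, it follows that $P_2(R) = O$ and $H(R) = [a]P_0(R)$. This point lies in $E[2]$, and it is nonzero when $a \notin 2\calO$. The index formula now gives (2) and (3).
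\end{proof}

\section{Reduction to four marks}\label{sec:Reduce}

Say that a marking has \emph{length} $n$ if its marks lie in $\bbP^1(k)$, one of them has weight $6$, and the other $n$ have weight $3$.

\begin{lem}\label{lem:Start}
For every marking $w$ there is a marking $w'$ of some length $n \ge 3$ with $w \to w'$.
\end{lem}

\begin{proof}
The first step is to make the marks rational, following \cite[Lem.~1.2]{Buonerba}, which is a variant of \cite[Thm.~4.4]{BT05}. Enlarge $w$ so that it has weight $6$ on a Galois stable set $S$ containing $\infty$. Let $\Phi \in \bbQ[z]$ be the minimal polynomial of an irrational point of $S$, with degree $d$. For $\deg \Psi < d$, the numerators $\Psi'\Phi - \Psi\Phi'$ of the derivatives $(\Psi/\Phi)'$ form a $d$-dimensional space of binary forms of degree $2d - 2$. By partial fractions, it has the basis $(\Phi/(z - \alpha))^2$, where $\alpha$ runs over the roots of $\Phi$. It therefore has no base points, and a general member has $2d - 2$ simple zeros, all outside $S$.

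Such a member is determined up to scale by its zeros, hence by some $d - 1$ of them. So the rational map sending a $(d-1)$-tuple of points to the member vanishing there is dominant, and it is defined over $\bbQ$. A general rational tuple thus gives $f = \Psi/\Phi \in \bbQ(z)$ of degree $d$ that is unramified on $S$ and has $2d-2$ simple critical points, at least $d - 1$ of them rational. Replace $S$ by the union of $f(S)$ and the branch values of $f$, again with weight $6$. The $d$ roots of $\Phi$ go to $\infty$, and at most $d - 1$ branch values are irrational. The number of irrational marks has dropped, so by induction all marks can be made rational.

Now suppose that the marks lie in $\bbP^1(k)$ and that two of them have even weight. By \eqref{eq:Critical}, the collapse of these two marks and a general third point of $\bbP^1(k)$ is safe. It lowers the number of marks of even weight. Repeat until at most one remains, then raise weights and add marks as needed.
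\end{proof}

\begin{prop}\label{prop:Reduce}
If $w$ has length $n \ge 4$, then $w \to w'$ for a marking $w'$ of length $n - 1$.
\end{prop}

\begin{proof}
The proof applies a Latt\`es map, a sextic map, and a collapse, in that order. Fix an embedding $\Qbar \subset \Qbar_7$, with absolute value normalized by $|7| = 1/7$.

\medskip
\noindent
\emph{Choice of the curve.} Put the mark of weight $6$ at $\infty$. Among four complex numbers, some three do not form an equilateral triangle. Choose three such marks of weight $3$, and choose a coordinate $x$ over $k$ in which they are $1, \zeta, \zeta^2$. The mark of weight $6$ is then a point $\tau \neq 0, \infty$ with $\tau^3 \neq 1$. Replacing $x$ by $1/x$ if necessary, assume also that $\tau^3 \neq -8$. Set
\[
t = \frac{4 - \tau^3}{3\tau^2}, \qquad \text{so that} \qquad t^3 - 1 = -\frac{(\tau^3 - 1)(\tau^3 + 8)^2}{27\tau^6} \neq 0.
\]
Pass to the coordinate $z$ of Lemma \ref{lem:Hesse}. The three chosen marks lie under points of order three on $\calE_t$. Since $\tau^3 + 3t\tau^2 - 4 = 0$, the mark of weight $6$ is a root $q \in k$ of $D$. Let $T = (q, 0) \in \calE_t[2]$.

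\medskip
\noindent
\emph{The Latt\`es map.} Take $N = j!$ with $j$ large, and apply $L_{N,T} \in k(z)$. It fixes $q$ and is unramified there. A mark of weight $3$ under a torsion point goes to $q$ with index at most two. The remaining marks, of which there are at most $n - 3$, go without ramification to a set $M \subset k$ containing no root of $D$. Hence $w \to w_1$, where $w_1$ has weight $6$ at $q$, weight $2$ at $\infty$ and the other two roots of $D$, and weight $3$ on $M$.

The points of $\calE_t$ over the marks lie in $\calE_t(K)$ for a finite extension $K$ of $\bbQ_7$. This group is profinite, so $[j!]R \to O$ for each such point $R$. Thus $M$ can be placed in any prescribed $7$-adic disk about $q$. If $M$ is empty, add to it one point of $k$ close to but different from $q$. Then $1 \le |M| \le n - 3$.

\medskip
\noindent
\emph{The sextic map.} Let $z_0 \in M$ minimize $|z_0 - q|$. Since $c \neq 0$, there are $a, b \in \calO$ with $H^*\omega = c_0 (z - z_0)\eta$ for some $c_0 \neq 0$. The claim is that if $j$ was large enough, then $H(R)$ is nontorsion for every $R \in W$ over $M$. The argument adapts the one for a quartic cover in \cite[\S1.5]{Buonerba}.

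Let $\log : E(\Qbar_7) \to \Qbar_7$ be the elliptic logarithm for $\omega$ (see \cite[Ch.~IV]{Silverman}). It is an $\calO$-linear map that vanishes on torsion. The function $s$ is a local coordinate at $R_0 = (q, 0) \in W$, and $P_0(R_0) = P_2(R_0) = O$. On a small disk about $R_0$, the functions $\log P_0$ and $\log P_2$ are therefore the power series primitives of $P_0^*\omega$ and $P_2^*\omega$ that vanish at $R_0$. This disk does not depend on $z_0$, $a$, or $b$. By linearity,
\[
\log H = c_0\big(I_1 - (z_0 - q) I_0\big), \qquad I_0 = \int_0^s \eta, \qquad I_1 = \int_0^s (z - q)\eta
\]
on this disk. Now $\eta = -3\,ds/D'(z)$ and $z - q = s^6/D'(q) + O(s^{12})$. So on a smaller punctured disk, still independent of $z_0$, $a$, and $b$, the function $I_0$ has no zeros and
\[
\left|\frac{I_1}{I_0}\right| = \left|\frac{z - q}{7}\big(1 + O(s^6)\big)\right| = 7\,|z - q|.
\]
For large $j$ this disk contains all points over $M$. At such a point $7|z - q| > |z_0 - q|$ by the choice of $z_0$, so $\log H \neq 0$. This proves the claim.

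The points of $\rho^{-1}(\{0,1,\infty\})$ are torsion, so $G(M)$ avoids $\{0,1,\infty\}$. Put $\nu = G(z_0)$. By Lemma \ref{lem:Sextic}(1) and (2), $G$ realizes $w_1 \to w_2$, where $w_2$ has weight $6$ at $1$, $\nu$, and $\infty$, and weight $3$ at $0$ and at the other points of $G(M)$. All of these marks lie in $\bbP^1(k)$, and at most $n - 3$ have weight $3$. These conclusions persist when $(a,b)$ is replaced by $(ma, mb)$ for a positive integer $m$.

\medskip
\noindent
\emph{The collapse.} It remains to choose $m$ so that the collapse of $\{1, \nu, \infty\}$ is safe for $w_2$. That collapse leaves one mark of weight $6$ and at most $(n - 3) + 2$ marks of weight $3$, which proves the proposition.

For each $z \in M$ choose a point $R$ over $z$, and let $\lambda_z = \log H(R) \neq 0$ be computed with the original pair $(a,b)$. Take $m = i!$ with $i$ large, so that $m \to 0$ in $\bbQ_7$ and $[m]H(R) \to O$. In terms of the logarithm $u$ near $O$, one has $X = u^{-2} - u^4/7 + \cdots$, hence $Y^2 = u^{-6}(1 + \frac{4}{7}u^6 + O(u^{12}))$. Since $1 - \rho = Y^2$, the map $G$ attached to $(ma, mb)$ satisfies
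\[
\frac{1 - G(z)}{1 - \nu} = \frac{1}{\alpha}\left(1 + \frac{4}{7}(\alpha - 1)(m\lambda_{z_0})^6 + O(m^{12})\right), \qquad \alpha = \left(\frac{\lambda_z}{\lambda_{z_0}}\right)^{6}.
\]
If $1/\alpha \notin \{-\zeta, -\zeta^2\}$, this ratio avoids $\{-\zeta, -\zeta^2\}$ for large $i$. Otherwise $\alpha \neq 1$, so the ratio tends to $1/\alpha$ without equaling it, and again it avoids $\{-\zeta, -\zeta^2\}$. The corresponding ratio $1/(1 - \nu)$ for the mark $0$ tends to $0$. By \eqref{eq:Critical}, the collapse is safe for large $i$.
\end{proof}

\section{The last four marks}\label{sec:Four}

The prime $2$ is inert in $k$. Let $v$ be its valuation, $\calO_{(2)}$ its local ring, and $\bbF_4$ its residue field. Call a marking of length $3$ \emph{separated} if, in some coordinate over $k$, its four marks have distinct reductions in $\bbP^1(\bbF_4)$.

\begin{prop}\label{prop:Separated}
If $w$ is separated, then $w \to w_0$.
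\end{prop}

\begin{proof}
Using $\PGL_2(\calO_{(2)})$, move the marks of weight $3$ to $x = 1, \zeta, \zeta^2$. The mark $t$ of weight $6$ then reduces to $0$ or $\infty$. After replacing $x$ by $1/x$ if necessary, $t \in 2\calO_{(2)}$. By Lemma \ref{lem:Hesse}, the mark of weight $6$ lies under the origin of $\calE_t$ and the other three lie under points of order three.

Choose any point $T = (q, 0)$ of order two, which need not be defined over $k$. The map $L_{6,T}$ sends all four marks to $q$, with index one at the mark of weight $6$ and index two at the others. The new marking has weight $6$ at $q$ and weight $2$ at $\infty$ and the other roots of $D$. Write $t = -2b/a$ with $a, b \in \calO$ and $a \notin 2\calO$. By Lemma \ref{lem:Sextic}(1) and (3), $G$ takes this marking to the one with weights $3,6,6$ at $0,1,\infty$. The collapse of these three points is safe, and it gives $w_0$ after a change of coordinate.
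\end{proof}

\begin{prop}\label{prop:Separate}
If $w$ has length $3$, then $w \to w'$ for a separated marking $w'$.
\end{prop}

\begin{proof}
Write $[\eps; n_1, n_2, n_3, n_4]$ for the marking with weights $n_1, \dots, n_4$ at $0, \eps, 1, \infty$, and abbreviate $[\eps; 6,6,6,6]$ to $[\eps]$. If $w$ is not separated, then a change of coordinate gives $w \to [\eps]$ with $\eps \in k^\times$ and $v(\eps) \ge 1$. All parameters $\eps$ below satisfy this inequality. Write $\eps \sim \eps'$ if $\eps'/\eps \in 1 + 2\calO_{(2)}$.

Two moves will be used to lower weights. The Latt\`es map $L_{2,O}$ for the double cover branched at the four marks, with origin over $0$, gives
\begin{equation}\label{eq:MoveL}
[\eps] \to [\eps; 6,2,2,2].
\end{equation}
The collapse of $\{0,1,\infty\}$ is $3\delta z(1 - z)/(z + \zeta^2)^3$. Its critical points are units, so it is safe, and $3\delta \equiv 1 \pmod 2$. It gives
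\begin{equation}\label{eq:MoveK}
[\eps; 6, n_2, 6, 6] \to [\eps'; 6, n_2, 3, 3], \qquad \eps' \sim \eps.
\end{equation}

Next consider the following maps. The second and third appear in \cite[\S2.3]{Buonerba}, the second in another coordinate.
\begin{align*}
f_1 &= z(2 - z) = 1 - (1 - z)^2, \\
f_2 &= \frac{27z(z - 1)^2}{(3z - 2)^3} = 1 + \frac{8 - 9z}{(3z - 2)^3}, \\
f_3 &= 1 - \big(1 + (\zeta^2 - 1)z\big)^3.
\end{align*}
Each fixes $0$ without ramification, sends $\{0,1,\infty\}$ into itself, and is unbranched outside this set. Their remaining properties are:
\begin{itemize}
\item $f_1$ has index two at $1$ and $\infty$. If $v(\eps) \ge 2$, it gives $[\eps; 6,6,3,3] \to [f_1(\eps)]$ with $f_1(\eps) \sim 2\eps$.
\item $f_2$ has index two at $1$ and $\infty$, and index three at $2/3$. If $v(\eps) \ge 4$, it gives $[\eps; 6,6,3,3] \to [f_2(\eps)]$ with $f_2(\eps) \sim \eps/8$.
\item $f_3$ has index three at $\infty$ and at the unit $1/(1 - \zeta^2) \neq 1$. It gives $[\eps; 6,2,2,2] \to [f_3(\eps)]$ with $f_3(\eps) \sim 3(1 - \zeta^2)\eps \sim \zeta\eps$.
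\end{itemize}
Precede each use of $f_1$ or $f_2$ by \eqref{eq:MoveK}, and each use of $f_3$ by \eqref{eq:MoveL}. Apply $f_1$ until $v(\eps) \equiv 1 \pmod 3$, then $f_2$ until $v(\eps) = 1$, then $f_3$ until $\eps \sim 2\zeta$. Finally apply \eqref{eq:MoveL} and \eqref{eq:MoveK}. The result is $[\eps; 6,2,3,3]$ with $\eps \sim 2\zeta$.

Multiply the coordinate by $2/\eps$. The marks are now $0, 2, y_0, \infty$, with weights $6,2,3,3$, and $y_0 = 2/\eps \equiv \zeta^2 \pmod 2$. The map
\[
f_4 = \frac{z(z - 2)^3}{(1 - 2z)^3} = 1 + \frac{(z - 1)(z + 1)^3}{(1 - 2z)^3}
\]
fixes $0$, $1$, and $\infty$. Its only critical points are $2$, $-1$, and $1/2$, which have index three and lie over $0$, $1$, and $\infty$ respectively. So it gives the marking with weight $6$ at $0$ and weight $3$ at $1$, $\infty$, and $f_4(y_0)$. Since $f_4(y_0) \equiv y_0^4 \equiv \zeta^2 \pmod 2$, this marking is separated.
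\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Marks}]
Lemma \ref{lem:Start} and repeated use of Proposition \ref{prop:Reduce} lead to a marking of length $3$. Now apply Propositions \ref{prop:Separate} and \ref{prop:Separated}.
\end{proof}

\section{Products of two curves}\label{sec:Products}

The following is a stronger form of the implication $(1) \Rightarrow (2)$ in Theorem \ref{thm:Main}.

\begin{thm}\label{thm:Strong}
Let $\Lam$ be either lattice in Theorem \ref{thm:Main}, and let $C_1, C_2$ be smooth projective curves over $\Qbar$. Each of the following surfaces is the target of a birational morphism from $\Gam \bs \bbB^2$ for some finite index subgroup $\Gam < \Lam$.
\begin{enumerate}
\item The blowup of $C_1 \times C_2$ at any finite set of $\Qbar$-points.
\item The quotient of $C_1 \times C_2$ by any subgroup of $F_1 \times F_2$, where $F_j$ is a finite group of $\Qbar$-automorphisms of $C_j$ whose point stabilizers have order dividing $6$.
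\end{enumerate}
\end{thm}

\begin{proof}
Theorem \ref{thm:Belyi} provides maps of type $(3,3,6)$ with prescribed simple poles. Composing with
\[
\frac{z^2}{4(z - 1)} = 1 + \frac{(z - 2)^2}{4(z - 1)}
\]
gives maps of type $(6,2,6)$ that still have simple poles at the prescribed points. Use the type belonging to $\Lam$.

For (1), choose $\beta_j$ to have simple poles at the $j$-th coordinates of the given points. Proposition \ref{prop:Cover} gives a birational morphism to $C_1 \times C_2$ that is the ordinary blowup near each of them, so it lifts to the blown up surface.

For (2), choose a map of the required type on $C_j/F_j$ with simple poles at the branch values of $C_j \to C_j/F_j$. The composite $\beta_j : C_j \to \bbP^1$ has the same type, and $\beta_1 \times \beta_2$ factors through the given quotient. Apply Proposition \ref{prop:Cover}.
\end{proof}

\begin{rem}
Part (2) applies to a bielliptic surface over $\Qbar$ with group $\bbZ/6$. This is the class for which the existence of a birational ball quotient was left open in \cite[\S8]{Stover}.
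\end{rem}

The converse is a standard consequence of rigidity.

\begin{lem}\label{lem:Rigid}
If $n \ge 2$ and a compact quotient of $\bbB^n$ rationally dominates a smooth projective curve $C$, then $C$ can be defined over $\Qbar$.
\end{lem}

\begin{proof}
Assume that $C$ has positive genus, and pass to a finite cover $Z$ of the ball quotient given by a torsion-free subgroup. Then $H^1(Z, T_Z) = 0$ \cite{CV}, so $Z$ can be defined over $\Qbar$ \cite{Shimura}. The rational map $Z \dashrightarrow C$ is a morphism, and it induces a surjection from $\Alb(Z)$ to the Jacobian $J$ of $C$. The kernel is generated by an abelian subvariety and finitely many torsion points, so it is defined over $\Qbar$. Using a $\Qbar$-point of $Z$ as base point, the composite $Z \to \Alb(Z) \to J$ is then defined over $\Qbar$. So is its image, which is a translate of $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
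Theorem \ref{thm:Strong} gives $(1) \Rightarrow (2)$, and $(2) \Rightarrow (3) \Rightarrow (4)$ is immediate. A ball quotient dominating a surface has dimension at least two, so Lemma \ref{lem:Rigid} gives $(4) \Rightarrow (1)$.
\end{proof}

\section{Surfaces with $\kappa(V) \le 1$}\label{sec:Kodaira}

Say that a smooth projective surface $V$ is \emph{covered by a product} if there is a surjective morphism $S \to V$, where $S$ is the blowup of a product of two curves at a finite, possibly empty, set of distinct points.

\begin{lem}\label{lem:Spread}
If $V$ is covered by a product, then the conclusion of Theorem \ref{thm:Kodaira} holds for $V$. Moreover, the blowup of $V$ at finitely many general points is covered by a product.
\end{lem}

\begin{proof}
The curves, the points, $V$, and the morphism are all defined over a finitely generated $\Qbar$-subalgebra of $\bbC$. After localizing, they form smooth projective families over an irreducible $\Qbar$-variety, with distinct points and a surjective morphism in every fiber. The fiber over a $\Qbar$-point is a deformation $V'$ of $V$ that is the image of a surface as in Theorem \ref{thm:Strong}(1). Apply that theorem and pass to a torsion-free subgroup of finite index.

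For the second assertion, $S \to V$ is \'etale over a general point of $V$, and the fiber misses the exceptional curves. Blow up those fibers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Kodaira}]
Suppose first that $\kappa(V) \le 1$. Surfaces obtained from deformation equivalent surfaces by the same number of blowups are deformation equivalent. By Lemma \ref{lem:Spread}, it is therefore enough to show that each minimal $V$ deforms to a surface covered by a product. The cases are given by the Enriques classification \cite{Beauville}.

\medskip
\noindent
\emph{The plane and ruled surfaces.} The plane is the symmetric square of $\bbP^1$. A geometrically ruled surface over a curve $B$ is the projectivization of a rank two bundle, which after twisting has determinant $\calO_B$ or $\calO_B(p)$. Two rank two bundles with the same determinant are extensions of a common pair of line bundles, so they lie in a connected family. Hence $V$ deforms to $B \times \bbP^1$ or to $\bbP(\calO_B \oplus \calO_B(p))$. Both are images of the blowup of $B \times \bbP^1$ at one point.

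\medskip
\noindent
\emph{Abelian surfaces.} If $C \subset V$ is a smooth ample curve, then addition maps $C \times C$ onto $V$.

\medskip

Every K3 surface deforms to a projective elliptic one, and all remaining surfaces are elliptic. So let $V \to B$ be a relatively minimal elliptic fibration, with multiple fibers of multiplicities $d_1, \dots, d_r$ and Euler number $12\chi \ge 0$.

\medskip
\noindent
\emph{Elliptic surfaces with $\chi = 0$.} Every fiber is a multiple of a smooth curve. After a finite base change and normalization the fibration is smooth, and after a further \'etale base change it is a product \cite[VI.7, VI.8]{Beauville}. Thus $V$ is covered by a product.

\medskip
\noindent
\emph{Elliptic surfaces with $\chi > 0$.} Relatively minimal elliptic surfaces with the same positive Euler number, base genus, and multiplicities are deformation equivalent \cite[Ch.~I, Thm.~7.6]{FM}. It suffices to construct one that is covered by a product.

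Let $A$ be an elliptic curve, and choose $a_i \in A$ of order $d_i$. Remove $2\chi + r$ points from $B$, and let the fundamental group of the complement act on $A$ as follows. The handle generators act trivially. The first puncture acts by $u \mapsto -u - \sum a_i$, the next $2\chi - 1$ by $u \mapsto -u$, and the last $r$ by translation by $a_1, \dots, a_r$. The product of these automorphisms is the identity, and they generate a finite group $F$. Let $C \to B$ be the associated branched cover with group $F$, and let $F$ act diagonally on $C \times A$.

Nontrivial translations act freely on $A$. So there are finitely many points with nontrivial stabilizer, and each such stabilizer has order two and acts by $-1$ on the tangent space. If $S$ is the blowup of these points, then $S/F$ is smooth and projective. It is an elliptic surface over $B$ whose singular fibers are $2\chi$ fibers of type $I_0^*$ and smooth curves with multiplicities $d_1, \dots, d_r$. It is relatively minimal with Euler number $12\chi$, as required.

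\medskip
\noindent
\emph{The remaining assertions.} A surface with an \'etale cover that is a product is covered by a product. A smooth surface of degree $d$ in $\bbP^3$ deforms to the Fermat surface. If $C$ is the curve $x_0^d + x_1^d + x_2^d = 0$ and $\xi^d = -1$, then the map
\[
([x_0 : x_1 : x_2], [y_0 : y_1 : y_2]) \longmapsto [x_0y_2 : x_1y_2 : \xi x_2y_0 : \xi x_2y_1]
\]
of Shioda and Katsura \cite{SK} from $C \times C$ to that surface is dominant. Its base locus is the reduced finite set $x_2 = y_2 = 0$, so it becomes a morphism after blowing up those points. Lemma \ref{lem:Spread} completes the proof.
\end{proof}

\section{Products of three curves}\label{sec:Three}

This section uses the following theorem of Buonerba \cite[Part II]{Buonerba}. If a curve $B$ over $\Qbar$ has genus at least two and admits a Galois map to $\bbP^1$, then every curve over $\Qbar$ is dominated by a connected finite \'etale cover of $B$. The fibration below is due to Deraux \cite{Deraux}, and the use of the commensurator follows an idea of Clozel \cite{Clozel}.

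\begin{proof}[Proof of Theorem \ref{thm:Three}]
Necessity is Lemma \ref{lem:Rigid}. For sufficiency, let $C_1, C_2, C_3$ be defined over $\Qbar$. Apply Theorem \ref{thm:DM} to $\mu = (3,3,3,3,3,1)/8$, for which $\Lam_\mu < \PU(3,1)$ is arithmetic \cite[\S14]{DM}. No three of the first four points can coincide, so their cross ratio is a morphism $\lambda : Q_\mu \to \bbP^1$. The preimage of $\{0,1,\infty\}$ is a union of divisors $D_{ij}$ with $r_{ij} = 4$. Hence $\lambda$ and $1 - \lambda$ have meromorphic fourth roots on $\bbB^3$. These define a nonconstant holomorphic map $\phi$ from $\bbB^3$ to the Fermat quartic $B$, invariant under a finite index subgroup of $\Lam_\mu$.

The group $\PU(3,1)$ is transitive on $\bbB^3$ with irreducible isotropy. So the differentials of the maps $\phi \circ g$, for $g \in \PU(3,1)$, span the cotangent space at the origin. The commensurator of $\Lam_\mu$ is dense \cite{Borel}, so it contains $g_1, g_2, g_3$ for which these differentials are independent. The maps $\phi \circ g_j$ are invariant under a common torsion-free finite index subgroup $\Gam$, and they define a surjective map $\Gam \bs \bbB^3 \to B \times B \times B$.

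Choose connected \'etale covers $B_j \to B$ dominating $C_j$. A component of the pullback of $B_1 \times B_2 \times B_3$ to $\Gam \bs \bbB^3$ is a smooth compact arithmetic ball quotient. It maps onto $B_1 \times B_2 \times B_3$, and hence onto $C_1 \times C_2 \times C_3$.
\end{proof}

\end{document}
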